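\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lx}{\lessapprox}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Defocusing $L^2$-critical NLS with infinite mass]{Global well-posedness and scattering for the defocusing $L^2$-critical nonlinear Schr\"odinger equation in $\R$ with rough data of infinite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one dimensional defocusing quintic Schr\"odinger equation is globally well-posed and scatters in the critical Besov space $B^0_{2,q}(\R)$ for every $2\le q<\infty$, with no restriction on the size of the data. The case $q=2$ is a theorem of Dodson. For $q>2$ the data may have infinite mass as well as infinite energy. The proof combines the $I$-method with an almost Morawetz estimate. Its main step is an induction on frequency whose gain is independent of the mass of the low frequencies.
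\end{abstract}
\maketitle

\section{Introduction}

We consider the initial value problem
\begin{equation}\label{nls}
iu_t+u_{xx}=|u|^4u,\qquad u(0,x)=u_0(x),\qquad x\in\R,\ t\in\R .
\end{equation}
Smooth solutions conserve the mass $\int|u|^2dx$ and the energy
$$E(u)=\int_\R |u_x|^2+\tfrac13|u|^6\,dx .$$
The equation and the mass are invariant under the scaling $u^\lambda(t,x)=\lambda^{-1/2}u(t/\lambda^2,x/\lambda)$.

The problem is locally well-posed in $H^s$ for $s\ge0$ \cite{CW} and ill-posed for $s<0$ \cite{CCT}. The $I$-method gave global solutions for $s>1/2$ \cite{CKSTT} and then for $s>4/9$ \cite{Tz}. De Silva, Pavlovi\'c, Staffilani and Tzirakis \cite{DPST} reached $s>1/3$ by adding an interaction Morawetz estimate for the smoothed solution. Dodson \cite{D1} finally proved global well-posedness and scattering in $L^2$, by concentration compactness and induction on the mass.

The critical local theory does not stop at $L^2$. It extends to the Besov spaces $B^0_{2,q}$, in which the $L^2$ norms of the dyadic pieces are only $q$-summable. For $2<q<\infty$ one has
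$$L^2\subsetneq B^0_{2,q}\subset\bigcap_{s<0}H^s .$$
Planchon \cite{Pl} treated small data in such spaces for the $L^2$-critical equation in the plane. For the two dimensional Navier--Stokes equations, where the conserved energy is also critical, Gallagher and Planchon \cite{GP} passed from $L^2$ to large data in critical Besov spaces. For \eqref{nls} there is no parabolic smoothing, and an induction on the mass is not possible when the mass is infinite. Large rough data of infinite mass were treated for the subcritical cubic equation in \cite{VV}. We know of no such result for \eqref{nls} at the critical scaling.

The following is our main result. The solution space $X^q$ is defined in Section \ref{s2}.

\begin{thm}\label{main}
Let $2\le q<\infty$. For every $u_0\in B^0_{2,q}(\R)$ the problem \eqref{nls} has a global solution $u\in C(\R;B^0_{2,q})\cap X^q(\R)$. It is unique in $X^q(J)$ for every interval $J\ni0$, and the map $u_0\mapsto u$ is locally Lipschitz from $B^0_{2,q}$ to $X^q(\R)$. Moreover there are $u_\pm\in B^0_{2,q}$ such that
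$$\lim_{t\to\pm\infty}\|u(t)-e^{it\partial_x^2}u_\pm\|_{B^0_{2,q}}=0 .$$
\end{thm}

For example, the theorem applies to every multiple of the function with
$$\widehat{u_0}(\xi)=(2+|\xi|)^{-1/2}\big(\log(2+|\xi|)\big)^{-\delta},\qquad \delta>0 .$$
For $\delta\le1/2$ these data are not in $L^2$, and $\delta=0$ corresponds to the self-similar singularity $|x|^{-1/2}$. We do not treat $q=\infty$, or data whose mass is infinite at low frequencies. Our bounds depend on the profile of $u_0$. Dodson's theorem is used once, for the behavior of the low frequencies as $t\to\pm\infty$. The global well-posedness statement does not depend on it, even when $q=2$.

We now outline the proof. The mass of $u_0$ below frequency $2^\ell$ grows only like a power of $\ell$. By pigeonholing, there are long runs of dyadic scales on which the pieces of $u_0$ are smaller than a negative power of $\ell$. After rescaling the middle of such a run to frequency $1$, we are in the following position. The smoothed datum $Iu_0$ has energy $O(\eps^2)$, and its mass is at most $M=\eps^{-A}$, where $A$ depends on $q$. We want to keep $E(Iu)$ small for all time.

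The increment of $E(Iu)$ is controlled by a quantity $\Q(K)$, which measures the interactions of the frequencies above $K$. An almost Morawetz estimate in the spirit of \cite{DPST} gives only $\Q(1)\lesssim M^2$. However, we prove that for an absolute constant $C$, and up to logarithms,
\begin{equation}\label{intro}
\Q(CK)\lesssim\eps^4+\eps^2\Q(K).
\end{equation}
Raising the cutoff $A+2$ times then removes the loss. It is essential that $M$ does not appear in \eqref{intro}. The reason it does not is that a fast wave crosses the energy of the slow part $v$ only once, and this energy is small.

The idea of pairing high frequency mass with low frequency energy is due to Su and Zhao \cite{SZ}. They used it, together with an induction on frequency of the kind introduced by Dodson \cite{D2}, to treat the cubic equation on $\R^3$ for all $s>1/2$. For related recent work in the plane see \cite{plane,W}. In one dimension there is a further difficulty: the potential $|v|^4$ is not controlled by the energy density $|v_x|^2+|v|^6$, and the phase shift it causes is large. We use that its derivative is so controlled. We also remove, by a correction term, the part of the equation that couples the frequencies $\xi$ and $-\xi$. Our bilinear estimates come from the identity of Planchon and Vega \cite{PV}. We learned the use of such estimates uniformly in translations, together with corrected densities, from Ifrim and Tataru \cite{IT}.

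\subsection*{Organization of the paper}
Section \ref{s2} contains notation and known estimates. In Section \ref{s3} we give the local theory, state the main a priori estimate, and prove \eqref{intro}. Section \ref{s4} contains the almost Morawetz estimate and the Strichartz bounds that follow from it. The proof of Theorem \ref{main} is completed in Section \ref{s5}.

\section{Notation and preliminaries}\label{s2}

\subsection{Notation}
We write $F(u)=|u|^4u$, $L=i\partial_t+\partial_x^2$, $D=-i\partial_x$ and $f^h(t,x)=f(t,x+h)$. The norm $\|\cdot\|_r$ is that of $L^r(J\times\R)$, where $J$ is the time interval under consideration. Frequencies are always spatial.

Let $0\le\varphi\le1$ be smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $N\in2^{\mathbb Z}$ put $P_{\le N}=\varphi(D/N)$ and $P_N=P_{\le N}-P_{\le N/2}$. We write $u_{\le N}=P_{\le N}u$ and $u_N=P_Nu$. We also set $\Pi_1=P_{\le1}$ and $\Pi_N=P_N$ for $N\ge2$.

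\subsubsection*{Translation remark}
By an \emph{average} we mean an integral against a measure of total variation $O(1)$. A multiplier whose symbol is smooth and adapted to an interval is an average of translations. A multilinear operator with a fixed $C_c^\infty$ symbol is an average of products of translates. If $P$ has kernel $k$, then
\begin{equation}\label{comm}
[P,V]f=-\int_0^1\!\!\int_\R h\,k(h)\,(V_x)^{-sh}f^{-h}\,dh\,ds .
\end{equation}
All our estimates for products are uniform under independent translations of the factors. We therefore discard such multipliers without further comment.

Fix an even Schwartz function $\theta\ge0$ with $\int\theta=1$, $\theta(0)>0$ and $\widehat\theta$ supported in $[-1,1]$. If $f$ has frequency $O(1)$, $\|\cdot\|$ is a seminorm and $p\ge1$, then
\begin{equation}\label{unsmooth}
\sup_h\|f^h\|^p\lesssim\sup_{h_0}\int\theta(h-h_0)\|f^h\|^p\,dh .
\end{equation}
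Indeed, $f=k*f$ with $k$ Schwartz, and $|k|\lesssim\sum_n(1+n^2)^{-1}\theta(\cdot-cn)$ for small $c>0$. The claim follows from Jensen's inequality.

\subsection{Definition of spaces}
We set
$$\|f\|_{B^0_{2,q}}=\Big(\sum_{N\ge1}\|\Pi_Nf\|_{L^2}^q\Big)^{1/q},\qquad
\|u\|_{X^q(J)}=\Big(\sum_{N\ge1}\|\Pi_Nu\|_S^q\Big)^{1/q},$$
where
$$\|f\|_S=\|f\|_{L^\infty_tL^2_x}+\|f\|_6+\|Lf\|_{6/5}.$$
The $S$ norm is invariant under the scaling. If $f$ has frequency $O(N)$, Bernstein's inequality and interpolation give
\begin{equation}\label{bern}
N^{-1/2}\|f\|_\infty+N^{-1/8}\|f\|_8+N^{-1/9}\|f\|_{L^9_tL^6_x}\lesssim\|f\|_S .
\end{equation}
We shall also use the following consequence of H\"older's inequality:
\begin{equation}\label{holder}
\|fgf_3f_4f_5\|_{6/5}\le\|fg\|_2^{8/9}\big(\|f\|_\infty\|g\|_8\big)^{1/9}\prod_{i=3}^5\|f_i\|_8 .
\end{equation}

\subsection{Some known estimates}
The Strichartz inequality \cite{Tao} states that, for $t_0\in J$,
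\begin{equation}\label{str}
\|f\|_S\le C_0\big(\|f(t_0)\|_{L^2}+\|Lf\|_{6/5}\big).
\end{equation}
It also shows that $X^q(J)\subset C(J;B^0_{2,q})$. Data in $H^\infty$ give global solutions in $C(\R;H^\infty)$, which we call smooth.

Dodson's theorem \cite{D1} (see also \cite{TVZ}) states that every solution of \eqref{nls} with $\|u_0\|_{L^2}\le m$ is global and obeys $\|u\|_{L^6(\R\times\R)}\le C(m)$. We need it in the following form.

\begin{lem}\label{dodson}
If $w$ is smooth, $\|w\|_{L^\infty_tL^2_x}\le m$ and $\|Lw-F(w)\|_{6/5}\le b$, then $\|w\|_S\le C(m,b)$.
\end{lem}
\begin{proof}
Split $J$ into $O(1+(b/b_0)^{6/5})$ intervals on which the error is at most $b_0$. On each of them let $w'$ be the solution of \eqref{nls} that agrees with $w$ at the left endpoint. Subdivide into $C(m)$ intervals on which $\|w'\|_6$ is small. On these, \eqref{str} bounds $\|w-w'\|_S$ by a constant times the sum of $b_0$ and the initial difference, as long as that sum is small. If $b_0=b_0(m)$ is small enough, this can be iterated and gives $\|w-w'\|_S\le1$.
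\end{proof}

For a function $w$ put $\rho=|w|^2$, $j=2\im(\bar ww_x)$ and
$$\alpha=\rho_t+j_x,\qquad\beta=j_t+\partial_x(4|w_x|^2-\rho_{xx}).$$
If $Lw=\V w+G$ with $\V$ real, then
\begin{equation}\label{sources}
\alpha=2\im(\bar wG),\qquad\beta=-2\V_x\rho+2\im\big(\overline{Dw}\,G+\bar w\,DG\big).
\end{equation}
We call $\dd_N(w)=\|\alpha\|_1+N^{-1}\|\beta\|_1$ the \emph{defect} of $w$. If $w$ has frequency $O(N)$, then $\dd_N(w)\lesssim\|w\|_S^2$.

The next lemma is the identity of \cite{PV} with error terms.

\begin{lem}\label{pv}
Let $w_1,w_2$ have frequency $O(N)$, and let $\pi_1,\pi_2\ge0$ be integrable functions. Let $\mu$ be either the Dirac mass at $0$ or $\theta\,dh$. Put
$$m_i=\|w_i\|^2_{L^\infty_tL^2_x},\qquad d_i=\|\mu*\alpha_i\|_1+N^{-1}\|\mu*(\beta_i+\partial_x\pi_i)\|_1 .$$
Then
$$\int\Big(\|\partial_x(w_1^h\bar w_2)\|_2^2+\|\pi_1^h\rho_2\|_1\Big)d\mu(h)\lesssim N(m_1m_2+m_1d_2+m_2d_1).$$
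\end{lem}
\begin{proof}
The functional
$$\int\!\!\iint_{x>y}\big(j_1^h(x)\rho_2(y)-\rho_1^h(x)j_2(y)\big)\,dx\,dy\,d\mu(h)$$
is $O(Nm_1m_2)$. Differentiate it in time. The terms containing $\alpha_i$ or $\beta_i+\partial_x\pi_i$ have time integral $O(N(m_1d_2+m_2d_1))$. The remaining terms give the $\mu$-average of
$$\int\big(4|\partial_xw_1|^2\rho_2+4|\partial_xw_2|^2\rho_1+2\partial_x\rho_1\partial_x\rho_2-2j_1j_2+\pi_1\rho_2+\pi_2\rho_1\big)dx,$$
where all quantities with index $1$ are translated by $h$. The first four terms add up to $4|\partial_x(w_1\bar w_2)|^2$.
\end{proof}

In particular, if $f$ and $g$ have frequency $O(N)$ and Fourier supports at distance $\gtrsim N$, then
\begin{equation}\label{bil}
\|fg\|_2\lesssim N^{-1/2}\|f\|_S\|g\|_S .
\end{equation}

\section{The local theory and the $I$-method}\label{s3}

\subsection{The nonlinearity in $X^q$}

\begin{lem}\label{quint}
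Let $N_0,\dots,N_5\ge1$ be dyadic, with minimum $N_{\min}$ and maximum $N_{\max}$. Let $f_i$ have the frequency localization of $\Pi_{N_i}$. Then
$$\|\Pi_{N_0}(f_1\bar f_2f_3\bar f_4f_5)\|_{6/5}\lesssim\Big(\frac{N_{\min}}{N_{\max}}\Big)^{1/6}\prod_{i=1}^5\|f_i\|_S .$$
\end{lem}
\begin{proof}
By H\"older's inequality we may assume $N_{\min}\ll N_{\max}$. Some input $f_a$ has frequency $N\sim N_{\max}$. If $N_{\min}$ is the frequency of an input $f_b$, then \eqref{bil} and \eqref{bern} give
$$\|f_af_b\|_3\le\|f_af_b\|_2^{1/2}\|f_a\|_6^{1/2}\|f_b\|_\infty^{1/2}\lesssim(N_{\min}/N)^{1/4}\|f_a\|_S\|f_b\|_S,$$
and we place the other inputs in $L^6$.

Otherwise $N_0=N_{\min}$. Cut each input into $O(1)$ parts with frequencies in intervals of length $cN$, with $c$ small. A product of parts contributes only if two of the intervals are at distance $\gtrsim N$, since otherwise the product has frequency $\sim N$. Estimate that pair by \eqref{bil} and the other three parts in $L^9_tL^6_x$. This bounds the product in $L^{6/5}_tL^1_x$ with the factor $N^{-1/6}$. Bernstein's inequality contributes $N_0^{1/6}$.
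\end{proof}

To sum this estimate we use that, for $c>0$,
\begin{equation}\label{sum}
\sum_{N_2,\dots,N_5}\Big(\frac{N_{\min}}{N_{\max}}\Big)^{c}\lesssim_c\min\Big(\frac{N_0}{N_1},\frac{N_1}{N_0}\Big)^{c/2}.
\end{equation}

Elements of $X^q$ are locally in $L^5_{t,x}$. To see this, apply \eqref{bil} to $u_N$ and to a free wave of very small frequency that does not vanish on a given compact set $\Omega$. This gives $\|u_N\|_{L^2(\Omega)}\lesssim N^{-1/2}\|u_N\|_S$, and hence $\|u_N\|_{L^5(\Omega)}\lesssim N^{-1/20}\|u_N\|_S$. So \eqref{nls} makes sense in distributions for $u\in X^q$, and this is what we mean by a solution. By Lemma \ref{quint} and \eqref{sum}, $\Pi_NF(u)$ is the sum of its Littlewood--Paley expansion.

\begin{prop}\label{lip}
Let $u,u'\in X^q(J)$ have norms at most $R$. For $J'\subset J$ put $\sigma=\sup_N(\|\Pi_Nu\|_{L^6(J'\times\R)}+\|\Pi_Nu'\|_{L^6(J'\times\R)})$. Then
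\begin{equation}\label{lip1}
\Big(\sum_N\|\Pi_N(F(u)-F(u'))\|^q_{L^{6/5}(J'\times\R)}\Big)^{1/q}\lesssim R^2\sigma^2\|u-u'\|_{X^q(J')}.
\end{equation}
If $u$ and $u'$ are solutions and $0\in J$, then
$$\|u-u'\|_{X^q(J)}\le C(R,q)\|u(0)-u'(0)\|_{B^0_{2,q}}.$$
\end{prop}
\begin{proof}
Take the geometric mean of Lemma \ref{quint} and H\"older's inequality in $L^6$. Then \eqref{sum} and Young's inequality give \eqref{lip1}. Given $\sigma_0>0$, only $O((R/\sigma_0)^q)$ pieces of $u$ and $u'$ have $S$ norm larger than $\sigma_0$. Hence $J$ splits into $C(R,\sigma_0,q)$ intervals on which $\sigma\le2\sigma_0$. Choose $R\sigma_0$ small, apply \eqref{str} and \eqref{lip1} on each interval, and iterate.
\end{proof}

\subsection{The a priori estimate}
Theorem \ref{main} will follow from the next proposition.

\begin{prop}\label{apriori}
There is $\eta>0$ such that for every integer $A\ge1$ there are $B,\eps_0>0$ with the following property. Let $\eps\le\eps_0$ be a power of $2$, and let $u$ be a smooth solution with
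\begin{enumerate}
\item $\|P_{\le1}u_0\|_{L^2}^2\le M:=\eps^{-A}$;
\item $\|P_Nu_0\|_{L^2}\le\eps$ for $\eps^B\le N\le\eps^{-B}$;
\item $\|P_Nu_0\|_{L^2}\le\eta$ for all $N\ge1$.
\end{enumerate}
Then $\|u\|_{X^q(\R)}\le C(\eps,A,q)(1+\|u_0\|_{B^0_{2,q}})$ for $2\le q<\infty$.
\end{prop}

We now set up its proof. From here on, implicit constants may depend on $A$ unless they are called absolute. We write $X\lx Y$ for $X\lesssim|\log\eps|^CY$ with $C=C(A)$.

Fix a small absolute constant $\kappa$ and then a large absolute dyadic constant $\Gamma$. Put
$$K_j=\Gamma^{4j}\ \ (0\le j\le A+2),\qquad K_\sharp=K_{A+2},\qquad K_*=\Gamma^2K_\sharp,$$
$$\Lambda_0=M^{100},\qquad\Lambda=\Lambda_0^{1000},\qquad U=u_{\le\Lambda_0},$$
$$a_N=\min\big(\eta,\ \eps\max(1,N/16\Lambda)^{1/100}\big).$$
Note that $K_*=O(1)$. For $B$ large, the hypotheses and Bernstein's inequality give
\begin{equation}\label{data}
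\begin{gathered}
\|P_{\le K_*}u_0\|_{L^2}^2\lesssim M,\qquad E(P_{\le K_*}u_0)\lesssim\eps^2,\\
\|P_Nu_0\|_{L^2}\le a_N\quad(N\ge1).
\end{gathered}
\end{equation}

A \emph{window} is an interval $W=\pm[e^{(n-1)\kappa},e^{(n+1)\kappa}]$ with $n\in\mathbb Z$. Its frequency is $N_W=e^{n\kappa}$. Let $P_W$ be a smooth partition of unity adapted to the windows and symmetric under $\xi\mapsto-\xi$, and put $u_W=P_Wu$.

Two windows are \emph{close} if they have the same sign and their indices differ by at most $3$. Otherwise they are \emph{separated}, and their distance is comparable to the larger of their frequencies. Let $z_W$ be the sum of the $u_{W'}$ over the windows of the same sign as $W$ whose index differs from that of $W$ by at most $100$.

Let $J=[0,T]$. We define $\Q(K)$ as the least number such that
\begin{align}
\|\partial_x(u_W^h\bar u_{W'})\|_2^2&\le\Q(K)\max(N_W,N_{W'}),\label{qa}\\
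\big\||u_{\le K}|^3u_W^h\big\|_2^2&\le\Q(K)/N_W,\label{qb}\\
\|(\partial_xu_{\le K})\,u_W^h\|_2^2&\le\Q(K)/N_W\qquad\text{if }N_W\ge4K,\label{qc}
\end{align}
for all $h$ and all windows with frequencies in $[K/2,4\Lambda]$.

For the rest of this section and in Section \ref{s4} we assume the following bootstrap hypotheses on $J$:
\begin{gather}
E(u_{\le K_*}(t))+\max_{K_*/4\le N_W\le4\Lambda_0}\|u_W(t)\|_{L^2}^2\le\eps^2|\log\eps|\quad(t\in J),\tag{H1}\\
\|u_N\|_S\le4C_0a_N\quad(N\ge\Lambda_0),\tag{H2}\\
\Q(K_\sharp)\le\eps^3,\tag{H3}\\
\|U\|_8+\sup_h\sup_{N\ge16\Lambda_0}N^{1/2}\|U^hu_N\|_2\le\Lambda_0 .\tag{H4}
\end{gather}
Since $\|f\|_{L^\infty}^4\lesssim E(f)$, hypotheses (H1) and (H2) imply
\begin{equation}\label{small}
E(u_{\le K})\lx\eps^2,\qquad\|u_{\le K}\|_\infty^2\lx\eps,\qquad\|u_W\|_{L^\infty_tL^2_x}\lx\eps
\end{equation}
for dyadic $K\le K_*$ and $1/2\le N_W\le4\Lambda$. In particular $\|U\|_\infty\le\Lambda_0$.

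\subsection{Estimates for products}
We first dispose of the frequencies above $\Lambda$. Consider a product of five functions, each equal to $U$ or to some $u_N$ with $N>\Lambda_0$, up to conjugation. Suppose it contains $U$ and its largest frequency is $N'\ge16\Lambda_0$. By \eqref{holder}, \eqref{bern}, (H2) and (H4),
\begin{equation}\label{withU}
\|\text{product}\|_{6/5}\lesssim\Lambda_0^4(N')^{-1/18}.
\end{equation}

\begin{lem}\label{far}
The function $\Phi=P_{\le\Lambda^{1/2}}\big(F(u)-F(u_{\le\Lambda})\big)$ satisfies
$$\|\Phi\|_1\le\Lambda^{-2/5},\qquad\|\Phi\|_{6/5}\le\Lambda^{-1/25}.$$
\end{lem}
\begin{proof}
Expand $u=U+\sum_{N>\Lambda_0}u_N$. Each term has largest frequency $N'>\Lambda$, and there are $O(\log^4N')$ terms for each $N'$. The second bound follows from Lemma \ref{quint} and \eqref{withU}.

For the first bound, note that a nonzero term has two inputs $g_1,g_2$ of frequency $\sim N'$. If it does not contain $U$, split it as in the proof of Lemma \ref{quint}. Then apply \eqref{bil} to one pair and place the other three inputs in $L^6$. If it contains $U$ once, use $\|Ug_1\|_2$ and three $L^6$ norms. Otherwise use $\|Ug_1\|_2\|Ug_2\|_2$ and one $L^\infty$ norm. In each case the $L^1$ norm is $O(\Lambda_0^3(N')^{-1/2})$.
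\end{proof}

Now fix a level $K=K_j$. Write $\Q=\Q(K)$ and $v=u_{\le K}$, and decompose
$$u_{\le\Lambda}=v+\sum_W(P_{\le\Lambda}-P_{\le K})u_W .$$
We call the summands \emph{pieces}. There are $\lx1$ nonzero pieces, and each is an average of translates of the corresponding $u_W$. A \emph{factor} is $v$ or a piece, possibly conjugated and translated. By \eqref{small}, a factor of frequency $O(N)$ is $O(N^{1/2})$ in $L^\infty$.

\begin{lem}\label{prod}\leavevmode
\begin{enumerate}
\item[(i)] If $g,g'$ are separated pieces and $N$ is the larger of their frequencies, then $\|gg'\|_2^2\lesssim\Q/N$.
\item[(ii)] A product of four factors of frequency $O(N)$ that includes a piece has squared $L^2$ norm $O(N\Q)$.
\item[(iii)] A product of six factors that includes at least three pieces, two of them separated, has $L^1$ norm $O(\Q)$.
\item[(iv)] Suppose a product of ten factors consists of two pieces, one of which has the largest frequency present, three factors of frequency $O(1)$, two of frequency $O(N)$, and three others. Then its $L^1$ norm is $O(N\Q)$.
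\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from \eqref{qa} and Plancherel's theorem. The inequality $\int\rho^4\lesssim\|\rho\|_{L^1}^2\|\rho_x\|_{L^2}^2$ and \eqref{qa} give
\begin{equation}\label{l8}
\|u_W\|_8^8\lesssim N_W\Q .
\end{equation}
For (ii), let $g$ be the piece and use $|gf_1f_2f_3|^2\le\sum|g|^2|f_i|^6$ together with \eqref{qb} and \eqref{l8}.

In (iii), let $N$ be the largest frequency. Some separated pair contains a piece of frequency $\sim N$. Apply (i) to this pair and (ii) to the other four factors.

In (iv), let $g$ be the piece of largest frequency $N'$, and let $f_1,f_2,f_3$ be the factors of frequency $O(1)$. Then $\|f_1f_2f_3g\|_2^2\lesssim\Q/N'$. This follows from (ii) if $N'=O(1)$, and from \eqref{qb} and (i) otherwise. Place the two factors of frequency $O(N)$ in $L^\infty$ and apply (ii) to the remaining four.
\end{proof}

The mass of $v$ does not enter these bounds. For this reason we may not use $\|vg\|_2$ in this section.

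\subsection{Corrected high frequency pieces}
Let $Y=v^3\bar v$. For $\Gamma K\le N_W\le4\Lambda_0$ we define
$$\tilde u_W=u_W-Y\,\partial_x^{-2}\,\overline{u_{-W}} .$$
For $4\Lambda_0<N_W\le4\Lambda$ we set $\tilde u_W=u_W$. In both cases the frequencies of $\tilde u_W$ lie within $3\kappa N_W$ of $\pm N_W$, and $\|\tilde u_W\|_{L^\infty_tL^2_x}\lx\eps$. Moreover
\begin{equation}\label{corr}
|u_W-\tilde u_W|\le N_W^{-2}|v|^4\cdot\big(\text{an average of translates of }|u_{-W}|\big).
\end{equation}

\begin{lem}\label{defect}
If $\Gamma K\le N_W\le4\Lambda_0$, then $\dd_{N_W}(\tilde u_W)\lx\Q(K)+\eps^4$. If $4\Lambda_0<N_W\le4\Lambda$, then $\dd_{N_W}(\tilde u_W)\lesssim\eps^2$.
\end{lem}
\begin{proof}
The second statement follows from (H2). For the first, write $N=N_W$, $w=u_W$, $w'=u_{-W}$, $\tilde w=\tilde u_W$, $z=z_W$ and $u_{\le\Lambda}=v+z+r$. Every piece in $r$ is separated from $w$.

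A monomial in $v,\bar v,z,\bar z$ has frequencies in $W$ only if it contains one more $z$ than $\bar z$. Hence
$$P_WF(v+z)=P_W(\V z),\qquad\V=3|v|^4+6|v|^2|z|^2+|z|^4 .$$
The terms of $F(u_{\le\Lambda})$ that contain $r$ once and $v$ four times are $3|v|^4r+2Y\bar r$. Their projection is $2P_W(Y\overline{z_{-W}})$. Therefore $Lw=\V w+2Y\bar w'+G_0$, where
$$G_0=[P_W,\V]z+2[P_W,Y]\overline{z_{-W}}+P_W\mathcal R+P_W\Phi .$$
Here each term of $\mathcal R$ contains at least two pieces, one of them from $r$.

Put $b=\partial_x^{-2}\bar w'$, so that $Lb=2\bar w'-\partial_x^{-2}\overline{Lw'}$. The term $2Y\bar w'$ cancels in the equation for $\tilde w=w-Yb$, and we get $L\tilde w=\V\tilde w+G$ with
$$G=G_0+\V Yb+Y\partial_x^{-2}\overline{Lw'}-(LY)b-2Y_xb_x .$$
Both $G$ and $\tilde w$ have frequency $O(N)$. By \eqref{sources},
$$\dd_N(\tilde w)\lesssim\sup_h\|G\tilde w^h\|_1+N^{-1}\|\V_x|\tilde w|^2\|_1 .$$
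We substitute $Lw'=P_{-W}(F(u_{\le\Lambda})+\Phi)$, and in $LY$ we substitute $v_t=iv_{xx}-iP_{\le K}(F(u_{\le\Lambda})+\Phi)$. By Lemma \ref{far}, all terms containing $\Phi$ contribute $O(\Lambda_0\Lambda^{-2/5})\le\eps^4$. The other terms fall into three groups.

\smallskip
\emph{Terms with a derivative.} These come from the two commutators, from $Y_xb_x$, from the part of $(LY)b$ that contains $v_x$ or $v_{xx}$, and from $\V_x$. We have
$$|\V_x|\lesssim(|v|^2+|z|^2)\big(|v||v_x|+|\partial_x|z|^2|\big).$$
By \eqref{comm}, each of these terms is bounded by averages of
$$N^{-1}|v_x|\,|g\,g'f_1f_2f_3|\qquad\text{or}\qquad N^{-1}\big|\partial_x|z|^2\big|\,|g\,g'f_1f_2|,$$
where $g,g'$ are pieces of frequency $\sim N$ and the $f_i$ are factors of frequency $O(N)$. For the first expression apply \eqref{qc} to $v_xg$, and for the second apply \eqref{qa} to $\partial_x|z|^2$. Lemma \ref{prod}(ii) controls the remaining four factors. The result is $O(\Q)$.

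\smallskip
\emph{The product of $P_W\mathcal R$ with $w^h$.} Each of its terms is $O(\Q)$ by Lemma \ref{prod}(iii).

\smallskip
\emph{Terms with ten factors.} It remains to consider the product of $P_W\mathcal R$ with $(Yb)^h$, and the products of $\tilde w^h$ with
$$\V Yb,\qquad Y\partial_x^{-2}\overline{P_{-W}F(u_{\le\Lambda})},\qquad|v|^3\,|P_{\le K}F(u_{\le\Lambda})|\,|b| .$$
Each is bounded by averages of $N^{-2}$ times a product of ten factors, which includes three copies of $v$ and two pieces. A frequency $\gg N$ can occur only among the five inputs of a copy of $F$ whose output has frequency $O(N)$. In that case two of these inputs are pieces of comparable frequency. So Lemma \ref{prod}(iv) applies and gives $O(N^{-1}\Q)$.

Summing over the $\lx1$ terms completes the proof.
\end{proof}

\subsection{The increment of the modified energy}
At level $K$ our $I$-operator is $I=P_{\le\Gamma^2K}$. The smoothed solution $V=Iu$ solves
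$$LV=F(V)+G,\qquad G=IF(u)-F(Iu).$$
Its energy density $e=|V_x|^2+\frac13|V|^6$ obeys $e_t+p_x=R$, where
\begin{equation}\label{eflux}
p=2\im\big(\bar V_x(V_{xx}-F(V))\big),\qquad R=2\im\big(\overline{DV}\,DG+\overline{F(V)}\,G\big).
\end{equation}

\begin{lem}\label{incr}
Let $a,b\in\{0,1\}$. Let $\mathcal A_a$ be the supremum of $N\|(D^av)^hg\|_2^2$ over all $h$ and all pieces $g$ of frequency $N\ge4K$. Then
\begin{equation}\label{incr1}
\big\|\theta*\im\big(\overline{D^aV}\,D^bG\big)\big\|_1\lx\Q+(\mathcal A_a\Q)^{1/2}+\eps^4 .
\end{equation}
Moreover,
\begin{equation}\label{incr2}
\|\theta*R\|_1\lx\Q(K)+\eps^4 .
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{far} we may replace $u$ by $u_{\le\Lambda}$. Expand into factors. A term of \eqref{incr1} has five \emph{inputs}, coming from $G$, and one \emph{test factor}, coming from $V$.

The term vanishes unless some input is a piece of frequency at least $\Gamma^2K/10$. The convolution with $\theta$ then annihilates it unless the two largest frequencies belong to pieces and are comparable. We discard the terms that vanish and drop $\theta$ in the others. Let $g$ be a piece of largest frequency $N$.

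\emph{Case 1: the test factor is $v$.} Pair $D^av$ with $g$, and apply Lemma \ref{prod}(ii) to the other four factors. This gives $(\mathcal A_a\Q)^{1/2}$.

\emph{Case 2: the test factor is a piece and $g$ or one other input is the only further piece.} Call that input $g'$. Since $Iv=v$ and the symbol of $I$ is real and even, the corresponding part of $G$ is a multiple of $[I,|v|^4]g'$ or of $[I,Y]\bar g'$. By \eqref{comm} it contains $v_x$. Then \eqref{qc} and \eqref{qb} give $O(\Q)$.

\emph{Case 3: there are at least three pieces, two of them separated.} Lemma \ref{prod}(iii) applies.

\emph{Case 4: the test factor is a piece and there are at least three pieces, pairwise close.} Then $N=O(1)$. The total frequency can be at most $1$ only if exactly half of the pieces are conjugated. So the term has the form
$$\Lambda_m(z,\bar z,z,\bar z,f,\bar f),$$
where $z=z_W$ for some $W$, $f\in\{z,v\}$, and $\Lambda_m$ is the multilinear operator with one of $O(1)$ real symbols $m\in C_c^\infty(\R^6)$.

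Let $m'$ be obtained from $m$ by exchanging the two variables in each of the three pairs. Then $2i\im\Lambda_m=\Lambda_{m-m'}$. The symbol $m-m'$ vanishes when $\xi_1=\xi_2$, $\xi_3=\xi_4$ and $\xi_5=\xi_6$. Hence
$$m-m'=\sum_{l=1}^3(\xi_{2l-1}-\xi_{2l})m_l,\qquad m_l\in C_c^\infty .$$
Thus $\im\Lambda_m$ is an average of products in which one pair is replaced by $\partial_x(z^h\bar z)$ or $\partial_x(v^h\bar v)$, suitably translated. In the first case use \eqref{qa}. In the second apply \eqref{qc} to $v_xz$. Lemma \ref{prod}(ii) controls the other four factors, and we obtain $O(\Q)$.

This proves \eqref{incr1}. Since $\mathcal A_1\lesssim\Q$ by \eqref{qc}, it bounds the first term of $R$. The second term of $R$ has ten factors, of which five have frequency $O(1)$. As above, a term that survives the convolution with $\theta$ has two pieces at the largest frequency. Lemma \ref{prod}(iv) with $N=1$ completes the proof.
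\end{proof}

\subsection{Induction on frequency}

\begin{prop}\label{induct}
For $0\le j<A+2$ we have $\Q(K_{j+1})\lx\eps^4+\eps^2\Q(K_j)$.
\end{prop}
\begin{proof}
Let $K=K_j$ and $\mathcal E=\eps^4+\eps^2\Q(K)$. By Lemma \ref{defect}, every $\tilde u_W$ has defect $\lx\eps^{-2}\mathcal E$.

\emph{Step 1: two high frequencies.} Let $\Gamma K\le N_W\le N_{W'}$. Lemma \ref{pv} gives
$$\|\partial_x(\tilde u_W^h\overline{\tilde u_{W'}})\|_2^2\lx\mathcal EN_{W'} .$$
By \eqref{corr}, removing the corrections changes the undifferentiated product, in $L^2$, by at most a constant times
$$N_W^{-2}\|v\|_\infty\max_\pm\|u_{\pm W}\|_\infty\ \max_\pm\sup_h\big\||v|^3u^h_{\pm W'}\big\|_2\lx\eps^{3/2}\big(\Q(K)/N_{W'}\big)^{1/2}.$$
The derivative costs $O(N_{W'})$. Hence
\begin{equation}\label{step1}
\|\partial_x(u_W^h\bar u_{W'})\|_2^2\lx\mathcal EN_{W'} .
\end{equation}

\emph{Step 2: a high frequency and the energy of $Iu$.} Let $N=N_W\ge\Gamma^3K$ and $w=\tilde u_W$. Put
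$$Z=\sup_h\|(\theta*e)|w^h|^2\|_1 ,$$
which is finite because $u$ is smooth and $J$ is compact. The functional
$$\iint_{x>y}|w^h(x)|^2(\theta*e)(y)\,dx\,dy$$
is $\lx\eps^4$. Its time derivative is
$$\int\big(j^h\,\theta*e-|w^h|^2\,\theta*p\big)dx,$$
where $j$ is the momentum density of $w$, plus error terms. By Lemma \ref{defect} and \eqref{incr2}, the errors have time integral $\lx\mathcal E$.

Now $j=\pm2N|w|^2+2\operatorname{Re}(\bar w(D\mp N)w)$, and $(D\mp N)w$ is $\kappa N$ times an average of translates of $w$. Also, since $\|V\|_\infty\le1$, \eqref{eflux} bounds $|p|$ by $\Gamma^2K$ times an average of translates of $e$. The total variations of both averages are bounded by an absolute constant $C$. Integrating in time and taking the supremum in $h$, we find
$$\big(2N-C\kappa N-C\Gamma^2K\big)Z\lx\mathcal E .$$
We choose $\kappa$ small and $\Gamma$ large, so that $Z\lx\mathcal E/N$. By \eqref{unsmooth},
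\begin{equation}\label{step2}
\sup_h\big\|(|V_x|+|V|^3)\,u_W^h\big\|_2^2\lx\mathcal E/N_W
\end{equation}
holds with $\tilde u_W$ in place of $u_W$. By \eqref{corr} and the smallness of $\|v\|_\infty$, the correction is absorbed when we take the maximum over $W$ and $-W$. This proves \eqref{step2}.

\emph{Step 3: conclusion.} The bound \eqref{qa} at level $K_{j+1}=\Gamma^4K$ is contained in \eqref{step1}. Next, $u_{\le K_{j+1}}$ is the sum of $V$ and of $O(1)$ averages of translates of functions $u_{W''}$ with $\Gamma K\le N_{W''}\le3K_{j+1}$. The contribution of $V$ to \eqref{qb} and \eqref{qc} is bounded by \eqref{step2}.

If $N_W\ge4K_{j+1}$, then $W$ is separated from each $W''$, so \eqref{step1} gives $\|u_{W''}u_W^h\|_2^2\lx\mathcal E/N_W$. This suffices for both bounds. If $N_W<4K_{j+1}$, only \eqref{qb} is required. It follows from the $L^8$ bounds that \eqref{step1} yields as in \eqref{l8}.
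\end{proof}

\section{The almost Morawetz estimate}\label{s4}

In this section we work at the top level $K=K_\sharp$, where (H3) applies. Thus $v=u_{\le K_\sharp}$ and $V=Iu=u_{\le K_*}$. Every $\tilde u_W$ has mass and defect at most $1$.

\subsection{The estimate for $Iu$}
Define
$$\B=\|V\|_8^8+\sup_h\|\partial_x(V^h\bar V)\|_2^2+\sup_h\ \max_{K_*/4\le N_W\le4\Lambda}N_W^{-1}\|\partial_x(V^h\bar u_W)\|_2^2 .$$
If $N_W<K_*/4$, then $u_W$ is an average of translates of $V$, and so is $v$. Hence
\begin{equation}\label{vg}
\|v^hg\|_2^2\lesssim\B/N\qquad\text{for every piece $g$ of frequency }N\ge4K_\sharp .
\end{equation}

\begin{thm}\label{mor}
We have $\|V\|^2_{L^\infty_tL^2_x}\lesssim M$, $\B\lesssim M^2$ and $\Q(1)\lesssim M^2$. Moreover, the left side of {\rm(H4)} is at most $\Lambda_0/2$.
\end{thm}
\begin{proof}
Take $\pi=\frac43|V|^6$. By \eqref{sources} with $\V=|V|^4$,
$$\alpha=2\im(\bar VG),\qquad\beta+\pi_x=2\im\big(\overline{DV}G+\bar VDG\big).$$
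Let $d=\|\theta*\alpha\|_1+\|\theta*(\beta+\pi_x)\|_1$. Since $\int\theta=1$, \eqref{data} shows that the mass of $V$ is $O(M+d)$ on $J$.

Apply Lemma \ref{pv} with $\mu=\theta\,dh$ to a translate of $V$ and to $V$, and then to a translate of $V$ and to $\tilde u_W$. Remove $\theta$ by \eqref{unsmooth}. By \eqref{corr}, \eqref{qb} and (H3), replacing $\tilde u_W$ by $u_W$ changes the product with $V^h$ by $O(N_W^{-2})$ in $L^2$. We obtain
$$\B\lesssim(M+d)^2 .$$
On the other hand, \eqref{incr1}, \eqref{vg} and (H3) give
$$d\lx\eps^3+\eps^{3/2}\B^{1/2}\lx\eps^{3/2}(M+d).$$
Since $d$ is finite and $\eps$ is small, $d\le M$. This proves the first two claims.

We turn to $\Q(1)$. If both windows in \eqref{qa} have frequency at least $K_*/4$, we use (H3). Otherwise at least one of the two functions is an average of translates of $V$, and we use $\B$. If $N_W\ge4$, then $W$ is at distance $\gtrsim N_W$ from the frequencies of $u_{\le1}$. So $\|u_{\le1}u_W^h\|_2^2\lesssim\B/N_W$, which gives \eqref{qb} and \eqref{qc}. If $N_W<4$, then \eqref{qb} follows from the bound on $\|V\|_8$.

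Finally, $U$ is the sum of $V$ and of $\lx1$ averages of translates of functions $u_W$ with $K_*/2\le N_W\le4\Lambda_0$. By \eqref{l8},
$$\|U\|_8\lx M^{1/4}+\Lambda_0^{1/8}.$$
If $N\ge16\Lambda_0$, then $u_N$ has mass and defect $O(1)$ by (H2). Lemma \ref{pv} and \eqref{unsmooth} give
$$\|V^hu_N\|_2^2\lesssim M/N,\qquad\|\tilde u_W^hu_N\|_2^2\lesssim1/N .$$
The correction in $\tilde u_W$ is absorbed as in the proof of \eqref{step2}. So the left side of (H4) is $\lx M^{1/2}+\Lambda_0^{1/8}$.
\end{proof}

\subsection{Strichartz bounds for the high frequencies}
Above $\Lambda_0$ the interaction with the large mass is perturbative. However, the windows just below $\Lambda_0$ have no $L^6$ bound so far. We obtain one by a hole-filling argument.

\begin{prop}\label{middle}
For $\Lambda_0\le N\le\Lambda^{1/4}$ we have $\|Lu_N\|_{6/5}\le\eps$.
\end{prop}
\begin{proof}
Let $\Lambda_0/16\le N_W\le16\Lambda^{1/4}$ and $z=z_W$. We first claim that there is $g$ with $\|g\|_{6/5}\le\eps^{5/4}$ such that
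\begin{equation}\label{diag}
\chi(D)Lu=\chi(D)\big(F(z)+g\big)
\end{equation}
for every symbol $\chi$ supported within $\kappa N_W$ of $W$.

The term $\Phi$ is acceptable by Lemma \ref{far}. Expand $F(u_{\le\Lambda})-F(z)$ into factors, and keep only the terms whose frequencies can come within $\kappa N_W$ of $W$. The largest frequency $N'$ in such a term is $\gtrsim\Lambda_0$.

If the term contains $v$, then \eqref{holder}, \eqref{vg}, \eqref{l8} and Theorem \ref{mor} bound it in $L^{6/5}$ by $O(M^2(N')^{-1/18})=O(\eps^3)$. Otherwise it consists of five pieces. They cannot be pairwise close, since they would then all belong to $z$. So there is a separated pair that contains a piece of frequency $\sim N'$. We apply Lemma \ref{prod}(i) to this pair. Each of the other three pieces is $O((N')^{1/6})$ in $L^9$, by \eqref{l8} and the $L^\infty$ bound. The term is therefore $O(\eps^{3/2})$ by (H3). This proves \eqref{diag}.

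Choose smooth symbols $0\le\chi_k\le1$, $k\ge0$, supported within $\kappa N_W$ of $W$, such that
$$\chi_0=1\text{ on }W,\qquad\chi_{k+1}=1\text{ on }\operatorname{supp}\chi_k,\qquad|\chi_k^{(l)}|\lesssim_l(2^k/N_W)^l .$$
We may take them of total variation $2$. Then the operators $\chi_k(D)$ are uniformly bounded on $L^{6/5}$ and $L^6$. Let $z_k=\chi_k(D)u=\chi_k(D)z$. The expression $\chi_k(D)(F(z)-F(z_{k+1}))$ is quintilinear in $z$, with symbol
$$\chi_k(\xi_1-\xi_2+\xi_3-\xi_4+\xi_5)\Big(1-\prod_{i=1}^5\chi_{k+1}(\xi_i)\Big).$$
This symbol vanishes when all the $\xi_i$ are equal. By Taylor's formula, on the Fourier support of the inputs it equals $N_W^{-1}\sum_{l=1}^4(\xi_l-\xi_{l+1})m_l$, where the kernels of the $m_l$ have $L^1$ norm $O(2^{Ck})$. So the expression has $L^{6/5}$ norm
$$\lesssim2^{Ck}N_W^{-1}\sup_h\|\partial_x(z^h\bar z)\|_2\|z\|_9^3\lesssim2^{Ck}\eps^{3/2}.$$
Together with \eqref{diag} this gives
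$$Lz_k=\chi_k(D)F(z_{k+1})+g_k,\qquad\|g_k\|_{6/5}\lesssim2^{Ck}\eps^{5/4}.$$

Put $y_k=\|z_k\|_6^6$. After enlarging $C$, we can split $J$ into $O(2^{Ck}+\eps^{-3/5}y_{k+1})$ intervals on which $\|z_{k+1}\|_6^5$ and $\|g_k\|_{6/5}$ are at most $\eps^{1/2}$. On each of them \eqref{str} and \eqref{small} give $\|z_k\|_6\lesssim\eps^{1/2}$. Summing,
$$y_k\lesssim2^{Ck}\eps^3+\eps^{12/5}y_{k+1}.$$
The sequence $y_k$ is bounded, since $\|z\|_6<\infty$. Iterating, we get $y_0\lesssim\eps^3$ for $\eps$ small. Thus $\|u_W\|_6\lesssim\eps^{1/2}$.

It follows that $\|z_W\|_6\lesssim\eps^{1/2}$ for $\Lambda_0/4\le N_W\le4\Lambda^{1/4}$. For these windows \eqref{diag} gives $\|Lu_W\|_{6/5}\lesssim\eps^{5/4}$. Summing over the $O(1)$ windows that meet the frequencies of $u_N$ completes the proof.
\end{proof}

For the higher frequencies put $x_N=\|u_N\|_S$ and expand $u=U+\sum_{N'>\Lambda_0}u_{N'}$. We estimate the terms containing $U$ by \eqref{withU}, and the others by Lemma \ref{quint}, \eqref{sum} and (H2). For $N>\Lambda^{1/4}$ this gives
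\begin{equation}\label{high}
\|Lu_N\|_{6/5}\le C\eta^4\sum_{N'>\Lambda_0}\min\Big(\frac N{N'},\frac{N'}N\Big)^{1/12}x_{N'}+C\Lambda_0^4N^{-1/20},
\end{equation}
where $C$ is absolute.

\section{Proof of Theorem \ref{main}}\label{s5}

\begin{proof}[Proof of Proposition \ref{apriori}]
By time reversal it suffices to work on $J=[0,T]$, with bounds independent of $T$. Since $u$ is smooth, the quantities in (H1)--(H4) depend continuously on $T$. By \eqref{data} the hypotheses hold for small $T$. We show that they imply the same bounds with half the constants.

For (H4) this is part of Theorem \ref{mor}. For (H3), Proposition \ref{induct} and Theorem \ref{mor} give
$$\Q(K_\sharp)\lx\eps^4+\eps^{2(A+2)}\Q(1)\lx\eps^4 .$$

For (H1), the energy of $u_{\le K_*}$ changes by at most $\|\theta*R\|_1\lx\eps^3$, by \eqref{incr2}. By Lemma \ref{defect}, the mass of $\tilde u_W$ changes by $\lx\eps^3$ when $K_*/4\le N_W\le4\Lambda_0$. Also $\|u_W-\tilde u_W\|_{L^\infty_tL^2_x}\lx\eps^3$. In view of \eqref{data}, the left side of (H1) is $O(\eps^2)$.

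For (H2), we claim that $\|Lu_N\|_{6/5}\le a_N$ for all $N\ge\Lambda_0$. If $N\le\Lambda^{1/4}$, this is Proposition \ref{middle}. If $N>\Lambda^{1/4}$, it follows from \eqref{high} once $\eta$ is small, because $a_{N'}\le a_N\max(1,N'/N)^{1/100}$ and $\Lambda_0^4N^{-1/20}\le\Lambda_0^{-8}$. Then \eqref{str} gives $x_N\le2C_0a_N$.

Hence (H1)--(H4) hold for every $T$. The sequence $(x_N)$ lies in $\ell^q$ because $u$ is smooth. So \eqref{str}, \eqref{high} and Young's inequality yield, for $\eta$ small,
$$\Big(\sum_{N\ge\Lambda_0}x_N^q\Big)^{1/q}\le C(\eps,A,q)\big(1+\|u_0\|_{B^0_{2,q}}\big).$$

It remains to bound $w=Pu$, where $P=P_{\le\Lambda^{1/4}}$. Its mass is $O(M)$ by Theorem \ref{mor} and \eqref{small}, and
$$Lw-F(w)=P\Phi+PF(u_{\le\Lambda})-F(Pu_{\le\Lambda}).$$
Expand $u_{\le\Lambda}=U+\sum_{\Lambda_0<N\le\Lambda}u_N$. There are finitely many terms, and a term vanishes unless one of its inputs has frequency at least $\Lambda^{1/4}/10$. Each nonzero term is bounded in $L^{6/5}$ by \eqref{withU}, or by (H2) and H\"older's inequality. Lemma \ref{dodson} now gives $\|w\|_S\le C(\eps,A)$, which completes the proof.
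\end{proof}

This last step is the only use of Dodson's theorem. If the bound is allowed to depend on $T$, Bernstein's inequality controls $\|w\|_6$ directly.

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_0\in B^0_{2,q}$ and $c_n=\|\Pi_{2^n}u_0\|_{L^2}$. Fix an integer $A>4q$, and take $B$ and $\eps_0$ from Proposition \ref{apriori}. Let $\ell$ be a large integer, and let $\eps$ be a power of $2$ comparable to $\ell^{-1/(2q)}$.

Since $(c_n)\in\ell^q$, only $O(\ell^{1/2})$ indices satisfy $c_n>\eps/2$. Hence $[\ell,2\ell]$ contains a run of $\gtrsim\ell^{1/2}$ consecutive indices with $c_n\le\eps/2$. Let $n_0$ be the middle of this run and let $\lambda=2^{n_0}$. For $\ell$ large we have:
\begin{itemize}
\item $\eps\le\eps_0$, and the run contains all $n$ with $\eps^B\le2^n/\lambda\le\eps^{-B}$;
\item $c_n\le\eta/2$ for all $n\ge n_0$;
\item $\|P_{\le\lambda}f\|_{L^2}^2\lesssim\ell^2\le\eps^{-A+c}$ whenever $\|f-u_0\|_{B^0_{2,q}}\le1$, where $c=(A-4q)/2$.
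\end{itemize}
Let $\mathcal O$ be the open ball in $B^0_{2,q}$ with center $u_0$ and radius $\frac12\min(\eps,\eta)$. If a smooth solution $u$ has its datum in $\mathcal O$, then $u^\lambda$ satisfies the hypotheses of Proposition \ref{apriori}. Undoing the scaling, we get $\|u\|_{X^q(\R)}\le R_0$, with $R_0$ depending only on $u_0$ and $q$.

By Proposition \ref{lip}, the solution map is Lipschitz from $\mathcal O\cap H^\infty$ to $X^q(\R)$. Since $q<\infty$, this set is dense in $\mathcal O$, so the map extends to a Lipschitz map on $\mathcal O$. By \eqref{lip1} its values are solutions of \eqref{nls}. Uniqueness follows from Proposition \ref{lip}.

Finally, let $u\in X^q(\R)$ be the solution. Then $\sup_N\|\Pi_Nu\|_{L^6([T,\infty)\times\R)}\to0$ as $T\to\infty$, because $\|\Pi_Nu\|_6\to0$ as $N\to\infty$. By \eqref{lip1} with $u'=0$ and the Strichartz inequality, $e^{-it\partial_x^2}u(t)$ is Cauchy in $B^0_{2,q}$ as $t\to+\infty$. Its limit is $u_+$. The argument for $t\to-\infty$ is the same.
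\end{proof}

\begin{thebibliography}{99}
\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990).
\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{A refined global well-posedness result for Schr\"odinger equations with derivative}, SIAM J. Math. Anal. 34 (2002).
\bibitem{DPST} D. De Silva, N. Pavlovi\'c, G. Staffilani and N. Tzirakis, \emph{Global well-posedness and polynomial bounds for the defocusing $L^2$-critical nonlinear Schr\"odinger equation in $\R$}, arXiv:math/0702707.
\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=1$}, Amer. J. Math. 138 (2016).
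\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial}, arXiv:1405.0218.
\bibitem{GP} I. Gallagher and F. Planchon, \emph{On global infinite energy solutions to the Navier--Stokes equations in two dimensions}, Arch. Ration. Mech. Anal. 161 (2002).
\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023).
\bibitem{Pl} F. Planchon, \emph{Dispersive estimates and the 2D cubic NLS equation}, J. Anal. Math. 86 (2002).
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.
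\bibitem{Tao} T. Tao, \emph{Nonlinear dispersive equations}, CBMS 106, Amer. Math. Soc., 2006.
\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. 20 (2008).
\bibitem{Tz} N. Tzirakis, \emph{The Cauchy problem for the semilinear quintic Schr\"odinger equation in one dimension}, Differential Integral Equations 18 (2005).
\bibitem{VV} A. Vargas and L. Vega, \emph{Global wellposedness for 1D non-linear Schr\"odinger equation for data with an infinite $L^2$ norm}, J. Math. Pures Appl. 80 (2001).
\bibitem{W} J. Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems}, arXiv:2611.41180.
\bibitem{plane} \emph{Global well-posedness and scattering for defocusing nonlinear Schr\"odinger equations on $\R^2$ at almost critical regularity}, arXiv:2612.17276.
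\end{thebibliography}

\end{document}
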